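# The sharp conformal gap theorem in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M^4,g)$ be closed, with positive Yamabe constant and $\int\sigma_2>12\pi^2$. We prove that $M$ is diffeomorphic to $S^4$, and that $g$ is conformally round if it is Bach-flat. The constant is optimal, as the Fubini–Study metric shows. In particular, $\mathbb{CP}^2$ has the second largest volume among Einstein four-manifolds with $\mathrm{Ric}=3g$. The main tool is a lower bound for the self-dual Weyl energy that grows linearly in $b^+$.

## 1. Introduction

All manifolds are smooth, closed, connected and four-dimensional. Let $Y$ be the Yamabe constant, $R$ the scalar curvature and $E$ the trace-free Ricci tensor. We use the conformal invariants
$$
\mathcal S=\int_M\sigma_2=\int_M\Big(\frac{R^2}{24}-\frac{|E|^2}{2}\Big),\qquad \mathcal W^\pm=\int_M|W^\pm|^2 .
$$
The second requires an orientation, and $|W^\pm|$ is the Hilbert–Schmidt norm of $W^\pm$ as an endomorphism of $\Lambda^\pm$. The Gauss–Bonnet and signature formulas give
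$$
\mathcal W^++\mathcal W^-+\mathcal S=8\pi^2\chi,\qquad 2\mathcal W^++\mathcal S=4\pi^2(2\chi+3\tau). \tag{1.1}
$$
For the standard metrics on $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$, the values of $\mathcal S$ are $16\pi^2$, $12\pi^2$ and $\frac{32}{3}\pi^2$.

### Previous results

Chang, Qing and Yang [CQY, Theorem A] proved that a Bach-flat manifold with $Y>0$, $\int|W|^2\le\Lambda_0$ and $\mathcal S>(1-\epsilon_0)16\pi^2$ is conformally the round sphere, where $\epsilon_0=\epsilon_0(\Lambda_0)>0$. Li, Qing and Shi [LQS, Theorem 1.1] removed the Weyl bound. Both proofs use compactness and give no value for $\epsilon_0$.

The theorem of [CQY] was presented as a first step towards a sphere theorem in which $\mathcal S$ is compared with a constant, rather than with the Weyl energy. The conformal sphere theorem of Chang, Gursky and Yang [CGY2] assumes a bound on the ratio of the Weyl energy to $\mathcal S$. So do its extensions by Chang, Gursky and Zhang [CGZ], Zhang [Z] and Lai [La]. Such a hypothesis bounds the Euler characteristic in advance.

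For Einstein metrics on $S^4$ itself, there are volume gaps due to Gursky [G2] and to Akutagawa, Endo and Seshadri [AES]. For manifolds of arbitrary topology with $\mathrm{Ric}\ge3g$, Li, Miao and Zhang [LMZ, §1] record the open expectation that $\mathbb{CP}^2$ has the second largest volume.

### New results

**Theorem 1.** *Suppose that $Y(M,[g])>0$ and $\mathcal S\ge12\pi^2$.*

1. *Either $M$ is diffeomorphic to $S^4$, or $\mathcal S=12\pi^2$ and $(M,g)$ is conformally equivalent to $(\mathbb{CP}^2,g_{FS})$.*
2. *If $g$ is Bach-flat, then $(M,g)$ is conformally equivalent to the round $S^4$ or to $(\mathbb{CP}^2,g_{FS})$.*

Thus the gap theorem of [CQY] and [LQS] holds with $\epsilon_0=\frac14$, and with no larger value. Part 1 is the sharp form of the sphere theorem asked for in [CQY]. It assumes no equation for $g$ and no bound on the Weyl energy or the topology.

We also control the topology below $12\pi^2$.

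**Theorem 2.** *If $Y(M,[g])>0$ and $\mathcal S\ge\frac{98}{9}\pi^2$, then $M$ is diffeomorphic to $S^4$ or homeomorphic to $\mathbb{CP}^2$.*

**Corollary 3.** *If $\mathrm{Ric}=3g$ and $\mathrm{Vol}(M,g)\ge\frac{49}{27}\pi^2$, then $(M,g)$ is the round $S^4$ (volume $\frac83\pi^2$) or the Fubini–Study $\mathbb{CP}^2$ (volume $2\pi^2$).*

This settles the Einstein case of the expectation in [LMZ]. We do not claim that the thresholds in Theorem 2 and Corollary 3 are optimal. They cannot be lowered to $\frac{96}{9}\pi^2$ and $\frac{48}{27}\pi^2$, which are the values for $S^2\times S^2$.

All these results follow from one inequality.

**Theorem 4.** *Let $M$ be oriented, with $Y(M,[g])>0$ and $k=b^+(M)\ge1$. Then*
$$
\mathcal W^+\ \ge\ \frac{(6k+1)^2}{49k}\,\mathcal S .
$$

For $k=1$ this is Gursky's inequality $\mathcal W^+\ge\mathcal S$ [G1]. Gursky, Kelleher and Streets [GKS] bounded $b^+$ in terms of $\mathcal W^+/Y^2$ by a Cwikel–Lieb–Rozenblum argument, with much larger constants. The size of the constant is decisive here. To obtain a gap from (1.1), the coefficient of $k\mathcal S$ must exceed $\frac12$ for large $k$. Ours is $\frac{36}{49}$.

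### Method

We apply the Bochner formula to all self-dual harmonic forms at once, weighted by a positive definite $k\times k$ matrix function (§4). Since the derivatives of the weight do not commute, an error term appears. A matrix version of the conformal invariance of $\int\sigma_2$ contains the same commutator with a favourable sign (§3). We choose the weight by solving an elliptic system (§5), and the favourable term then absorbs the error (§6).

The matrix weight was suggested by the ADHM formulas for Dirac zero modes [CG]. The connection in §3 is the one used for harmonic metrics on flat bundles [Co]. Section 4 is a matrix form of the refined Kato argument for harmonic two-forms [Se].

## 2. Theorem 4 implies the other results

We use the following known results.

* **(A)** If $Y>0$, then $\mathcal S\le16\pi^2$ [CQY, (1.7)].
* **(B)** If $Y>0$ and $\mathcal S>0$, then $[g]$ contains a metric of positive Ricci curvature [CGY1].
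* **(C)** Let $M$ be simply connected, with $Y>0$. If $\mathcal W^++\mathcal W^-<\mathcal S$, then $M$ is diffeomorphic to $S^4$. If $\mathcal W^++\mathcal W^-=\mathcal S$ and $M$ is not diffeomorphic to $S^4$, then $(M,g)$ is conformal to $(\mathbb{CP}^2,g_{FS})$ [CGY2].
* **(D)** A Bach-flat metric on $S^4$ with $Y>0$ and $\mathcal W^++\mathcal W^-<8\pi^2$ is conformally round [CC, Theorem 2.1].
* **(E)** An oriented Einstein manifold with $R>0$ has $W^+\equiv0$ or $\mathcal W^+\ge\mathcal S$ [GL]. If $W^+\equiv0$, it is homothetic to the round $S^4$ or to $(\mathbb{CP}^2,g_{FS})$ (Hitchin; see [Be, Theorem 13.30]).

*Proof of Theorem 2.* By (B), $\pi_1(M)$ is finite. Applying (A) to the universal cover gives $|\pi_1(M)|\,\mathcal S\le16\pi^2$. Hence $M$ is simply connected. Orient it so that $k=b^+\le b^-$. By (1.1),
$$
2\mathcal W^++\mathcal S=4\pi^2(4+5b^+-b^-)\le16\pi^2(k+1). \tag{2.1}
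$$
If $k\ge1$, Theorem 4 gives
$$
16\pi^2(k+1)\ge\frac{72k+73+2/k}{49}\,\mathcal S>\frac{72(k+1)}{49}\,\mathcal S .
$$
This says $\mathcal S<\frac{98}9\pi^2$, a contradiction. So $b^+=0$. Now (2.1) gives $\mathcal S\le4\pi^2(4-b^-)$, and therefore $b^-\le1$.

If $b^-=0$, then $\mathcal W^++\mathcal W^-=16\pi^2-\mathcal S<8\pi^2<\mathcal S$, so $M$ is diffeomorphic to $S^4$ by (C). If $b^-=1$, then $\mathcal S\le12\pi^2$, and $M$ is homeomorphic to $\mathbb{CP}^2$ by Freedman's classification [F]. ∎

*Proof of Theorem 1.* We continue the preceding proof. If $b^-=1$, then $\mathcal S=12\pi^2$ and $\mathcal W^++\mathcal W^-=24\pi^2-\mathcal S=\mathcal S$. By (C), $g$ is conformal to $g_{FS}$. If $b^-=0$, then $M$ is diffeomorphic to $S^4$, and (D) applies when $g$ is Bach-flat. ∎

*Proof of Corollary 3.* Here $\mathcal S=6\,\mathrm{Vol}\ge\frac{98}9\pi^2$. As above, $M$ is simply connected and can be oriented so that $b^+=0$. Then (2.1) gives $\mathcal W^+\le8\pi^2-\mathcal S/2<\mathcal S$. Apply (E). ∎

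The rest of the paper proves Theorem 4.

## 3. A matrix $\sigma_2$ inequality

The indices $a,b,c$ refer to an orthonormal frame $e_1,\dots,e_4$ and are summed when repeated. We write $\Delta=\nabla_a\nabla_a$.

Let $h:M\to\mathrm{Sym}_k^+$ be a smooth map to the positive definite symmetric $k\times k$ matrices. Give the trivial bundle $V=M\times\mathbb R^k$ the metric
$$\langle v,w\rangle=v^Th^{-1}w .$$
Adjoints and Hilbert–Schmidt norms of endomorphisms of $V$ refer to this metric. Let $\nabla$ be the trivial connection coupled to the Levi-Civita connection, and put
$$
\varphi_a=\tfrac12(\nabla_ah)h^{-1},\qquad D=\nabla-\varphi .
$$
Each $\varphi_a$ is self-adjoint, and
$$
\nabla_a\langle v,w\rangle=\langle\nabla_av,w\rangle+\langle v,\nabla_aw\rangle-2\langle v,\varphi_aw\rangle. \tag{3.1}
$$
So $D$ is a metric connection. It acts on endomorphisms by $D_aX=\nabla_aX-[\varphi_a,X]$. Define
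$$
H_{ab}=D_a\varphi_b,\qquad H=H_{aa},\qquad N=\varphi_a\varphi_a,\qquad C_{ab}=[\varphi_a,\varphi_b].
$$
We have $\nabla_a\varphi_b=\frac12(\nabla_a\nabla_bh)h^{-1}-2\varphi_b\varphi_a$. It follows that the curvature of $D$ on $V$ is $-C_{ab}$, and that
$$
H_{ab}=\tfrac12(\nabla_a\nabla_bh)h^{-1}-\varphi_a\varphi_b-\varphi_b\varphi_a. \tag{3.2}
$$
Thus $H_{ab}$ is self-adjoint and symmetric in $a,b$. Each $C_{ab}$ is skew-adjoint, and we set
$$
|C|^2=-\operatorname{tr}(C_{ab}C_{ab})=2\operatorname{tr}N^2-2\operatorname{tr}(\varphi_a\varphi_b\varphi_a\varphi_b). \tag{3.3}
$$
For a constant $\mu>0$, define the self-adjoint endomorphism
$$
J_\mu(g,h)=\tfrac R6 I-\mu H-\mu^2N .
$$

**Proposition 5.** *For all $g$, $h$ and $\mu$,*
$$
\frac34\int\operatorname{tr}J_\mu^2\ \ge\ \frac k2\,\mathcal S+\Big(\mu^2+\frac{\mu^4}4\Big)\int|C|^2 .
$$

*Proof.* Let $P=\frac12(\mathrm{Ric}-\frac R6g)$, and set
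$$
T_{ab}=\tfrac12(\varphi_a\varphi_b+\varphi_b\varphi_a),\qquad K_{ab}=T_{ab}-\tfrac12N\delta_{ab},\qquad
\mathbf P_{ab}=P_{ab}I-\mu H_{ab}+\mu^2K_{ab}.
$$
Then $K_{aa}=-N$ and $\mathbf P_{aa}=J_\mu$. On endomorphism-valued symmetric two-tensors, consider the symmetric bilinear form
$$q(X,X')=\operatorname{tr}(X_{aa}X'_{bb}-X_{ab}X'_{ab}).$$
Since each $\mathbf P_{ab}$ is self-adjoint, Cauchy–Schwarz gives $q(\mathbf P,\mathbf P)\le\frac34\operatorname{tr}J_\mu^2$.

We compute the six terms in $\int q(\mathbf P,\mathbf P)$. Write $r=\mathrm{Ric}_{ab}\operatorname{tr}(\varphi_a\varphi_b)$. Pointwise,
$$
\begin{aligned}
q(PI,PI)&=\tfrac k2\sigma_2,\\
q(PI,D\varphi)&=(P_{cc}\delta_{ab}-P_{ab})\nabla_a\operatorname{tr}\varphi_b,\\
q(PI,K)&=-\tfrac R{12}\operatorname{tr}N-P_{ab}\operatorname{tr}(\varphi_a\varphi_b)=-\tfrac12r,\\
q(D\varphi,K)&=-\tfrac12\operatorname{tr}(HN+2H_{ab}T_{ab})=-\tfrac12\nabla_a\operatorname{tr}(N\varphi_a),\\
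q(K,K)&=\operatorname{tr}(N^2-T_{ab}T_{ab})=\tfrac14|C|^2 .
\end{aligned}
$$
The second line integrates to zero by the contracted Bianchi identity. The fourth is a divergence. The fifth uses (3.3).

For the remaining term, the Ricci identity reads
$$D_aD_b\varphi_a-D_bD_a\varphi_a=\mathrm{Ric}_{bc}\varphi_c-[C_{ab},\varphi_a].$$
Also $-\operatorname{tr}(\varphi_b[C_{ab},\varphi_a])=-\operatorname{tr}(C_{ab}C_{ab})=|C|^2$. Integrating by parts and using $H_{ab}=H_{ba}$, we get
$$
\int q(D\varphi,D\varphi)=\int\operatorname{tr}\big(\varphi_b(D_aD_b\varphi_a-D_bD_a\varphi_a)\big)=\int\big(r+|C|^2\big).
$$
In the sum the terms containing $r$ cancel, leaving
$$\int q(\mathbf P,\mathbf P)=\frac k2\mathcal S+\Big(\mu^2+\frac{\mu^4}4\Big)\int|C|^2.\qquad∎$$

**Lemma 6.** *For $u\in C^\infty(M)$, we have $J_\mu(e^{2u}g,\,e^{-2u/\mu}h)=e^{-2u}J_\mu(g,h)$.*

*Proof.* Put $\psi=\mu\varphi$, so that $J_\mu=\frac R6-\nabla_a\psi_a-\psi_a\psi_a$. The change replaces $\psi$ by $\psi-du$. Therefore $e^{2u}$ times the new $J_\mu$ equals
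$$
\Big(\tfrac R6-\Delta u-|du|^2\Big)-\Big(\nabla_a\psi_a-\Delta u+2u_a\psi_a-2|du|^2\Big)-\Big(\psi_a\psi_a-2u_a\psi_a+|du|^2\Big),
$$
which is $J_\mu(g,h)$. ∎

From now on $\mu=\frac76$, and we put
$$
Z=Z(g,h)=\tfrac{12}7J_{7/6}=\tfrac27R\,I-2H-\tfrac73N. \tag{3.4}
$$
Proposition 5 becomes
$$
\int\operatorname{tr}Z^2\ \ge\ \frac{96}{49}\,k\,\mathcal S+\frac{193}{27}\int|C|^2. \tag{3.5}
$$
By (3.2),
$$
Zh=-\Delta h+\tfrac5{12}(\nabla_ah)h^{-1}(\nabla_ah)+\tfrac27Rh. \tag{3.6}
$$

## 4. A weighted Bochner inequality

Let $\omega_1,\dots,\omega_k$ be self-dual harmonic two-forms. Regard $\omega=(\omega_1,\dots,\omega_k)^T$ as a section of $\Lambda^+\otimes V$. In an orthonormal basis $\eta_1,\eta_2,\eta_3$ of $\Lambda^+$, write $\omega=\sum_\alpha\eta_\alpha\otimes\omega^\alpha$, and define
$$B_{\alpha\beta}=\langle\omega^\alpha,\omega^\beta\rangle .$$
This is a positive semidefinite endomorphism of $\Lambda^+$. If its eigenvalues are $\lambda_1,\lambda_2,\lambda_3$, put
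$$\theta=\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1\ge0.$$
The trace-free part $B_0$ of $B$ satisfies
$$
|B_0|^2=\tfrac23\big(|B|^2-\theta\big). \tag{4.1}
$$

**Proposition 7.** *For every $h$,*
$$
2\int\langle W^+,B\rangle\ \ge\ \int\Big(\langle\omega,Z\omega\rangle+\frac R{21}\operatorname{tr}B-\frac83\sqrt\theta\,|C|\Big).
$$

*Proof.* Put $U_a=\varphi_a\omega$, so that $|U|^2=\langle\omega,N\omega\rangle$. Each $\omega_i$ satisfies the Weitzenböck formula
$$\nabla^*\nabla\omega_i+\tfrac R3\omega_i=2W^+\omega_i .$$
Pairing with $\omega$ and using (3.1), we obtain
$$
2\int\langle W^+,B\rangle=\int\Big(|\nabla\omega|^2-2\langle\nabla\omega,U\rangle+\tfrac R3|\omega|^2\Big).
$$
Since $D$ is metric,
$$\nabla_a\langle\omega,\varphi_a\omega\rangle=2\langle\nabla\omega,U\rangle-2|U|^2+\langle\omega,H\omega\rangle .$$
Subtract twice this divergence from the integrand and complete the square:
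$$
2\int\langle W^+,B\rangle=\int\Big(|\nabla\omega-3U|^2+\big\langle\omega,(\tfrac R3-2H-5N)\omega\big\rangle\Big). \tag{4.2}
$$

We estimate the square at a fixed point. Choose the $\eta_\alpha$ to diagonalize $B$. Write $\eta_\alpha=2^{-1/2}g(I_\alpha\cdot,\cdot)$, where the $I_\alpha$ are anticommuting orthogonal complex structures. After changing the sign of $\eta_3$ if necessary, $I_1I_2=I_3$. Define
$$
m:T^*M\otimes\Lambda^+\otimes V\to TM\otimes V,\qquad m(X)=\sum_{a,\alpha}I_\alpha e_a\otimes X_a^\alpha .
$$
Then $mm^*=3\,\mathrm{Id}$, so $|m(X)|^2\le3|X|^2$. The forms $\omega_i$ are coclosed, which says that $m(\nabla\omega)=0$. Hence
$$
|\nabla\omega-3U|^2\ge3|m(U)|^2\ge\tfrac83|m(U)|^2. \tag{4.3}
$$

If $(\alpha,\beta,\gamma)$ is a cyclic permutation of $(1,2,3)$, then $g(I_\alpha e_a,I_\beta e_b)=-g(e_a,I_\gamma e_b)$, which is skew in $a,b$. Therefore
$$
|m(U)|^2=|U|^2-2\sum_{\text{cyclic}}\langle\omega^\alpha,C_\gamma\omega^\beta\rangle,\qquad C_\gamma=\tfrac12g(e_a,I_\gamma e_b)\,C_{ab}.
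$$

The $C_{ab}$ are the components of the two-form $\varphi\wedge\varphi$, whose squared norm as a form is $\frac12|C|^2$. By cyclicity of the trace, $\operatorname{tr}(\varphi\wedge\varphi\wedge\varphi\wedge\varphi)=0$. So the self-dual and anti-self-dual parts of $\varphi\wedge\varphi$ both have squared norm $\frac14|C|^2$. The component along $\eta_\gamma$ is $-C_\gamma/\sqrt2$, and thus
$$\sum_\gamma|C_\gamma|^2=\tfrac12|C|^2 .$$
Since $C_\gamma$ is skew-adjoint,
$$|\langle\omega^\alpha,C_\gamma\omega^\beta\rangle|\le2^{-1/2}|C_\gamma|\sqrt{\lambda_\alpha\lambda_\beta}.$$
Cauchy–Schwarz now gives
$$
|m(U)|^2\ge\langle\omega,N\omega\rangle-\sqrt\theta\,|C|. \tag{4.4}
$$
Insert (4.3) and (4.4) in (4.2). The result follows because $\frac R3-2H-\frac73N=Z+\frac R{21}$. ∎

## 5. Existence of the weight

In this section, inequalities between symmetric matrices are inequalities of quadratic forms on $\mathbb R^k$.

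**Proposition 8.** *Suppose $\mathrm{Vol}(M,g)=1$. Let $\kappa>0$ be a smooth function, and let $Q\ge0$ be a smooth symmetric matrix function with $\int Q=I$. Then there is a smooth $h:M\to\mathrm{Sym}^+_k$ such that*
$$
-\Delta h+\tfrac5{12}(\nabla_ah)h^{-1}(\nabla_ah)+\kappa h=(\det h)^{-1/(6k)}\,Q .
$$

*Proof.* For $t\in[0,1]$, put $\beta_t=\frac5{12}t$ and $Q_t=tQ+(1-t)I$. Consider
$$
-\Delta h+\beta_t(\nabla_ah)h^{-1}(\nabla_ah)+\kappa h=G,\qquad G=(\det h)^{-t/(6k)}Q_t. \tag{5.1}
$$
If $h$ is a positive definite solution, then $f=h^{-1}$ satisfies
$$
\Delta f=(2-\beta_t)(\nabla_af)h(\nabla_af)-\kappa f+fGf. \tag{5.2}
$$
We first prove a priori estimates for smooth positive definite solutions. The letter $L$ denotes positive constants that may change from line to line but do not depend on $t$ or $h$.

*Step 1: an energy bound.* Give $\mathrm{Sym}_k^+$ the Riemannian metric $|\dot h|_*^2=\operatorname{tr}(h^{-1}\dot hh^{-1}\dot h)$, with distance $d_*$. We have $\operatorname{tr}(h^{-1}\Delta h)=\Delta\log\det h+|dh|_*^2$. Multiply (5.1) by $h^{-1}$, take the trace and integrate:
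$$
(1-\beta_t)\int|dh|_*^2+\int\operatorname{tr}(h^{-1}G)=k\int\kappa. \tag{5.3}
$$
Both terms on the left are nonnegative, so both are bounded.

The distance $d_*(h(x),h(y))$ is at most the integral of $|dh|_*$ along a minimizing geodesic from $x$ to $y$. The segment inequality [ChCo, Theorem 2.11] on the fixed manifold $(M,g)$ therefore gives the Poincaré inequality
$$\iint d_*(h(x),h(y))\,dx\,dy\le L\int|dh|_* .$$
Hence $h$ has a value $h_0=h(x_0)$ for which $\rho=d_*(h,h_0)$ satisfies $\int\rho\le L$. For fixed $\xi\ne0$, the function $h\mapsto\log\xi^Th\xi$ is $1$-Lipschitz for $d_*$. Thus
$$
e^{-\rho}h_0\le h\le e^{\rho}h_0. \tag{5.4}
$$

*Step 2: two-sided bounds.* Fix $\xi\neq0$ and let $y=\xi^Tf\xi$. By Cauchy–Schwarz,
$$|\nabla y|^2\le y\cdot\xi^T(\nabla_af)h(\nabla_af)\xi .$$
So (5.2) gives $\Delta\log y\ge-\kappa$. Green's representation formula and (5.4) yield
$$
\sup\log y\le\int\log y+L\le\log(\xi^Th_0^{-1}\xi)+L .
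$$
The constants do not depend on $\xi$, so
$$
h\ge L^{-1}h_0. \tag{5.5}
$$

Put $\delta=(\det h_0)^{-t/(6k)}$. By (5.5), $G\le L\delta I$. The gradient term in (5.1) is positive semidefinite. The maximum principle, applied to each function $\xi^Th\xi$, gives
$$
h\le L\delta I. \tag{5.6}
$$

Now let $\xi^T\xi=1$. Then $d\nu=\xi^TQ_t\xi\,dv_g$ is a probability measure with uniformly bounded density, so $\int\rho\,d\nu\le L$. Also $\operatorname{tr}(h^{-1}G)\ge\xi^TG\xi/\xi^Th\xi$. By (5.3), (5.4) and Jensen's inequality,
$$
L\ \ge\ \frac{\delta}{\xi^Th_0\xi}\int e^{-2\rho}\,d\nu\ \ge\ \frac{\delta}{\xi^Th_0\xi}\exp\Big(-2\int\rho\,d\nu\Big).
$$
Hence $h_0\ge L^{-1}\delta I$. Together with (5.5) and (5.6), this gives $L^{-1}\delta I\le h\le L\delta I$.

Taking determinants at $x_0$, we find that $\delta^{-k}\det h_0=(\det h_0)^{1+t/6}$ lies between two positive constants. The same is then true of $\delta$. So there is a constant $L_0$ such that
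$$
L_0^{-1}I\le h\le L_0I. \tag{5.7}
$$

*Step 3: a gradient bound.* Suppose there are solutions $h_j$, with parameters $t_j$, such that $\ell_j=\max|\nabla h_j|\to\infty$. Here we use the Euclidean norm on matrices. Rescale $g$ by $\ell_j^2$ and take normal coordinates at a maximum point.

By (5.1) and (5.7), the rescaled maps, their gradients and their Laplacians are uniformly bounded. By interior $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$ to a map $h:\mathbb R^4\to\mathrm{Sym}_k^+$. The limit satisfies (5.7) and $|\nabla h(0)|=1$, and it solves
$$\Delta h=\beta(\partial_ah)h^{-1}(\partial_ah)$$
weakly for some $\beta\in[0,\frac5{12}]$. It is smooth by elliptic regularity. We have $\Delta h\ge0$ and, as in (5.2), $\Delta(h^{-1})\ge0$.

If $y$ is a bounded subharmonic function on $\mathbb R^4$, its averages over the balls $B_r(0)$ tend to $\sup y$ as $r\to\infty$. Indeed, $y(x)$ is at most the average over $B_r(x)$, which differs from the average over $B_r(0)$ by $O(|x|/r)$.

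Apply this to each function $\xi^Th\xi$. The averages of $h$ converge to a matrix $h_\infty$, and $h\le h_\infty$ everywhere. Since $h_\infty-h\ge0$, the averages of $|h_\infty-h|$ tend to zero. By (5.7), the averages of $h^{-1}$ then converge to $h_\infty^{-1}$. But $h^{-1}$ is also subharmonic, so $h^{-1}\le h_\infty^{-1}$, that is, $h\ge h_\infty$.

Thus $h$ is constant, contradicting $|\nabla h(0)|=1$. We conclude that all solutions satisfy $|\nabla h|\le L_1$ for a constant $L_1$.

*Step 4: degree.* In the Banach space of $C^1$ symmetric matrix functions on $M$, consider the bounded open set
$$\Omega=\{h:\ (2L_0)^{-1}I<h<2L_0I,\ \ |\nabla h|<L_1+1\}.$$
On $\overline\Omega$ define
$$
\Phi_t(h)=(-\Delta+\kappa)^{-1}\Big[(\det h)^{-t/(6k)}Q_t-\beta_t(\nabla_ah)h^{-1}(\nabla_ah)\Big].
$$
This is a compact homotopy, because $(-\Delta+\kappa)^{-1}$ maps $C^0$ boundedly to $C^{1,1/2}$. Its fixed points are smooth solutions of (5.1). By Steps 2 and 3, none lies on $\partial\Omega$.

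The map $\Phi_0$ is constant. Its value $(-\Delta+\kappa)^{-1}I$ is a positive definite solution for $t=0$, so it lies in $\Omega$. The Leray–Schauder degree of $\mathrm{Id}-\Phi_t$ is therefore $1$ for all $t$, and $\Phi_1$ has a fixed point. ∎

**Corollary 9.** *Suppose $M$ is oriented, $Y(M,[g])>0$ and $k=b^+\ge1$. Let $\omega_1,\dots,\omega_k$ be an $L^2$-orthonormal basis of the self-dual harmonic forms. Then there are $\hat g\in[g]$ and a smooth $\hat h:M\to\mathrm{Sym}^+_k$ such that*
$$
\det\hat h=1,\qquad Z(\hat g,\hat h)=\hat Q\,\hat h^{-1},\qquad\text{where }\hat Q_{ij}=\langle\omega_i,\omega_j\rangle_{\hat g}.
$$

*Proof.* Harmonic two-forms and their $L^2$ inner products are conformally invariant. So we may assume $R_g>0$ and $\mathrm{Vol}(M,g)=1$. Apply Proposition 8 with $\kappa=\frac27R_g$ and $Q_{ij}=\langle\omega_i,\omega_j\rangle_g$. Put $z=(\det h)^{1/k}$. By (3.6), $Z(g,h)=z^{-1/6}Qh^{-1}$.

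Set $\hat g=z^{7/6}g$ and $\hat h=z^{-1}h$. Then $\det\hat h=1$ and $\hat Q=z^{-7/3}Q$. By Lemma 6,
$$Z(\hat g,\hat h)=z^{-7/6}Z(g,h)=z^{-4/3}Qh^{-1}=\hat Q\hat h^{-1}.\qquad∎$$

## 6. Proof of Theorem 4

We may assume $\mathcal S>0$. Since the statement is conformally invariant, we work with the metric and weight of Corollary 9 and drop the hats.

The equation $Z=Qh^{-1}$ says that $Zv=\sum_\alpha\langle\omega^\alpha,v\rangle\,\omega^\alpha$. Hence
$$
\operatorname{tr}Z=\operatorname{tr}B,\qquad\operatorname{tr}Z^2=\langle\omega,Z\omega\rangle=|B|^2. \tag{6.1}
$$
Since $\det h=1$, we have $\operatorname{tr}\varphi=0$ and $\operatorname{tr}H=0$. Taking the trace of (3.4) gives
$$\tfrac27kR=\operatorname{tr}B+\tfrac73\operatorname{tr}N\ge\operatorname{tr}B .$$
As $B\ge0$, it follows that
$$
\frac R{21}\operatorname{tr}B\ge\frac{(\operatorname{tr}B)^2}{6k}\ge\frac{|B|^2}{6k}. \tag{6.2}
$$

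Put
$$
p=\int|B|^2,\qquad x=\frac83\Big(\int|C|^2\Big)^{1/2},\qquad y=\Big(\int\theta\Big)^{1/2}.
$$
By (4.1), $y^2\le p$. Since $(\frac83)^2=\frac{192}{27}<\frac{193}{27}$, (3.5) and (6.1) give
$$
p-x^2\ge\frac{96}{49}\,k\,\mathcal S>0. \tag{6.3}
$$

Because $W^+$ is trace-free, $\langle W^+,B\rangle=\langle W^+,B_0\rangle$. Combine Proposition 7 with (4.1), (6.1) and (6.2), and apply Cauchy–Schwarz on both sides:
$$
\sqrt{\tfrac83\mathcal W^+}\,\sqrt{p-y^2}\ \ge\ 2\int\langle W^+,B\rangle\ \ge\ p-xy+\frac p{6k}. \tag{6.4}
$$
The right side is positive, since $x,y\le\sqrt p$. Therefore $p>y^2$.

The identity $(p-xy)^2-(p-x^2)(p-y^2)=p(x-y)^2$ shows that
$$p\ \ge\ p-xy\ \ge\ \sqrt{p-x^2}\,\sqrt{p-y^2}.$$
Insert this in (6.4), divide by $\sqrt{p-y^2}$, square, and use (6.3):
$$
\mathcal W^+\ \ge\ \frac38\Big(1+\frac1{6k}\Big)^2(p-x^2)\ \ge\ \frac{36}{49}\Big(1+\frac1{6k}\Big)^2k\,\mathcal S=\frac{(6k+1)^2}{49k}\,\mathcal S .
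$$
This proves Theorem 4, and with it Theorems 1 and 2 and Corollary 3. ∎
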